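# The finite basis problem for finite inverse semigroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finite inverse semigroup has a finite basis of identities if and only if its variety does not contain the six-element Brandt monoid. Kad'ourek proved this in 2003 when all subgroups are solvable. More generally, no finite algebra whose variety contains the Brandt monoid with inversion is finitely based. We deduce that every finite involution semigroup with an inherently nonfinitely based reduct is nonfinitely based. The method also answers a question of Gusev, O. Sapir and Volkov.

## 1. Introduction

Inverse semigroups are regarded as algebras with multiplication and inversion. Partial maps act on the right. The *Brandt monoid*
$$B=B_2^1=\{0,\,1,\,e_{00},\,e_{01},\,e_{10},\,e_{11}\}$$
consists of the empty map, the identity map, and the four one-point maps $e_{ij}\colon i\mapsto j$ on the set $\{0,1\}$. Throughout, $B$ carries its inversion $e_{ij}^{-1}=e_{ji}$.

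An algebra is *finitely based* if its identities follow from finitely many of them. A finite algebra $A$ is

- *inherently nonfinitely based* (INFB) if it lies in no finitely based locally finite variety;
- *strongly nonfinitely based* if no finite algebra $C$ of the same signature with $A\in\operatorname{var}C$ is finitely based.

The first property implies the second. We use the second in its absolute sense, so $C$ need not be associative.

### Previous results

Kleiman [11] proved that $B$ is not finitely based. His work [10, 11], together with the Oates–Powell theorem [12], also gives the following.

**(K)** *A finite inverse semigroup $S$ with $B\notin\operatorname{var}S$ is finitely based.*

Whether the converse holds is a problem that goes back to this work; see the survey [18]. For plain semigroups, the corresponding statement follows from M. Sapir's theorem that the reduct of $B$ is INFB [14]. That argument cannot work here, because no finite inverse semigroup is INFB when inversion is in the signature [16].

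To my knowledge, the best previous result is Kad'ourek's [9]: the converse of (K) holds **if all subgroups of $S$ are solvable**. This does not cover, for example, the symmetric inverse monoids of degree at least 5. The same solvability hypothesis appears in the theorem of Gusev and Volkov on involution power semigroups of groups [7, Theorem 1.3].

Recently Ren, Yue and Zhou [13] proved that the Brandt monoid is INFB as a semiring, and Shao and Yue [17] classified the finitely based finite naturally semilattice-ordered inverse semigroups. These results concern the signature $(+,\cdot)$, which does not include inversion.

### New results

**Theorem 1.** For a finite inverse semigroup $S$, the following are equivalent.

1. $S$ is finitely based.
2. $B\notin\operatorname{var}S$.
3. $aa^{-1}=a^{-1}a$ for every idempotent $e\in S$ and every $a\in eSe$.

The new implication is (1)⇒(2). By (3), the finite basis property for finite inverse semigroups is decidable in polynomial time from the multiplication table.

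A word $u$ is an *isoterm* for an algebra if the algebra satisfies no identity $u\approx v$ in which $v$ is a different word. A word is *sparse* [6] if between any two occurrences of the same variable there is a variable that occurs only once in the word.

**Theorem 2.** The following algebras are strongly nonfinitely based:

- (a) the Brandt monoid $B$ with inversion;
- (b) every finite semigroup for which all sparse words are isoterms.

Gusev, O. Sapir and Volkov [6] proved the version of (b) for monoids in which the algebra $C$ is required to be a semigroup. Their example is the 42-element monoid $IC_4$ of order-preserving extensive partial injections of a four-element chain. All sparse words are isoterms for $IC_4$, and it is not INFB [6]. They asked whether a semigroup that is not INFB can be strongly nonfinitely based relative to *all finite groupoids*. Part (b) answers this question: $IC_4$ is such a semigroup.

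An *involution semigroup* is a semigroup with a unary operation satisfying $x^{**}\approx x$ and $(xy)^*\approx y^*x^*$. Its *reduct* is the underlying semigroup. Auinger, Dolinka, Pervukhina and Volkov [2] gave a sufficient condition for the INFB property to pass from the reduct to the involution semigroup. We show that $B$ is the only obstruction.

**Theorem 3.** Let $S$ be a finite involution semigroup whose reduct is INFB. Then $S$ is INFB or $B\in\operatorname{var}S$. In either case, $S$ is strongly nonfinitely based.

### Method

Our argument resembles the proof by Almeida, Kufleitner and Shahzamanian that the pseudovariety of strongly Mal'cev nilpotent semigroups has infinite rank [1, Theorem 5.2]. They adjoin partial bijections to an aperiodic Brandt semigroup, read membership from the resulting inverse automaton, and arrange that the obstruction to membership is invisible to few generators. Our semigroups $T_w$ have a similar form.

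We find the obstruction by counting. We construct more words than a finite algebra has term functions, and the semigroups $T_w$ distinguish all these words. No information about subgroups is needed.

Words with widely spaced letters and few repeated factors were used in [6, 14]. The two-colourings in Section 3 are in the spirit of Kad'ourek's membership criterion for $\operatorname{var}B$ [8] and of the regions of Ehrenfeucht and Rozenberg [5]. The proof of Theorem 2 is self-contained.

## 2. A large family of words

Fix integers $k\ge3$ and $s\ge2$, and put
$$r=2k+5,\qquad d=2s,\qquad X=\{a_{i,j}:1\le i\le r,\ 1\le j\le s\}.$$
For $1\le i\le r$ and a permutation $\pi$ of $\{1,\dots,s\}$, define the *block*
$$\beta_i(\pi)=a_{i,\pi(1)}a_{i,\pi(2)}\cdots a_{i,\pi(s)}.$$
For each enumeration $\pi_1,\dots,\pi_{s!}$ of all these permutations, form the word
$$w=\prod_{j=1}^{s!}\beta_1(\pi_j)\beta_2(\pi_j)\cdots\beta_r(\pi_j).$$
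Let $W_{k,s}$ be the set of these words. It has $(s!)!$ elements, all of length $\ell=rs\cdot s!$.

**Lemma 4.** Every $w\in W_{k,s}$ has the following properties.

- **(W1)** A factor of length at least $d$ occurs only once in $w$.
- **(W2)** The positions of two occurrences of the same letter differ by more than $(k+2)d$.

*Proof.* An occurrence of a factor of length at least $2s$ contains a whole block of the displayed factorization. The maximal runs of letters with the same first index are exactly the blocks, and the blocks are pairwise different. Hence each block occurs only once as a factor. This gives (W1).

Two occurrences of a letter have at least $r-1$ whole blocks between them, and $(r-1)s=(k+2)d$. This gives (W2). ∎

For an algebra $A$, let $A^{(k)}$ be the variety defined by the identities of $A$ in at most $k$ variables. When multiplication is not associative, we bracket words from the left.

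**Lemma 5.** Let $A$ be a finite semigroup or involution semigroup. Suppose that for all $k\ge3$ and $s\ge2$, the variety $A^{(k)}$ satisfies no identity $w\approx w'$ with distinct $w,w'\in W_{k,s}$. Then $A$ is strongly nonfinitely based.

*Proof.* Suppose that $A\in\operatorname{var}C$, where $C$ is finitely based and has $m$ elements. Choose $k\ge3$ so that every identity in a finite basis for $C$ has at most $k$ variables. These identities hold in $A$, so $A^{(k)}\subseteq\operatorname{var}C$.

Therefore the words in $W_{k,s}$ induce pairwise different functions $C^{rs}\to C$. Hence
$$2^{s!-1}\le (s!)!\le m^{m^{rs}},$$
and so
$$s!-1\le (m^{r})^{s}\log_2m\qquad\text{for all }s\ge2.$$
The numbers $m$ and $r=2k+5$ do not depend on $s$, so this is false for large $s$. ∎

## 3. The Brandt monoid

Fix $w=w_1\cdots w_\ell\in W_{k,s}$, where the $w_j$ are letters. Let $Q=\{0,1,\dots,\ell\}$. View $Q$ as a path in which the edge from $j-1$ to $j$ has label $w_j$. Traversing this edge backwards reads $w_j^{-1}$. The *distance* between $p,q\in Q$ always means $|p-q|$.

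A word $\tau$ over $X\cup X^{-1}$ defines a partial bijection $[\tau]$ of $Q$: we have $p[\tau]=q$ when a walk labelled $\tau$ leads from $p$ to $q$. Let $T_w$ be the finite inverse semigroup of all $[\tau]$ with $\tau$ nonempty. Then
$$[w]=\{(0,\ell)\},\qquad [w']=\varnothing\quad\text{for }w'\in W_{k,s}\setminus\{w\}.\tag{1}$$

The *rank* of a partial bijection is the size of its domain. If $u,v$ are prefixes of $w$, then $[u^{-1}ww^{-1}v]=\{(|u|,|v|)\}$. So $T_w$ consists of the Brandt ideal of all maps of rank at most one, together with some partial bijections of larger rank.

**Lemma 6.** Suppose that $\tau$ is nonempty and $[\tau]$ has rank at least two.

- (a) Every walk labelled $\tau$ stays at distance less than $d$ from its starting point.
- (b) Distinct points of $\operatorname{dom}[\tau]$ are at distance more than $(k+2)d$.

*Proof.* A walk labelled $\tau$ from $p$ visits an interval $[p-\alpha,p+\gamma]$ and traverses every edge of it. The numbers $\alpha,\gamma\ge0$ and the word labelling this interval depend only on $\tau$. Two starting points $p\ne p'$ therefore give two occurrences in $w$ of a nonempty word of length $\alpha+\gamma$, shifted by $|p-p'|$. Now (W1) gives $\alpha+\gamma<d$, and (W2) gives (b). ∎

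**Proposition 7.** $T_w\in B^{(k)}$.

*Proof.* Fix $t_1,\dots,t_k\in T_w$. We show that every identity of $B$ in the variables $x_1,\dots,x_k$ holds under the substitution $x_i\mapsto t_i$.

Call an index $i$ *large* if $t_i$ has rank at least two. For each large $i$, fix a nonempty word $\tau_i$ with $t_i=[\tau_i]$.

**Step 1: the large maps have small orbits.** Form an undirected graph on $Q$ by joining $p$ to $pt_i$ whenever $i$ is large, $p\in\operatorname{dom}t_i$ and $pt_i\ne p$. By Lemma 6(a), adjacent vertices are at distance less than $d$.

Suppose this graph has a simple path with $k+1$ edges. Two of its edges come from the same index $i$. The path then contains two distinct points of $\operatorname{dom}t_i$, at distance less than $(k+1)d$. This contradicts Lemma 6(b).

Thus each connected component $Y$ satisfies $\max Y-\min Y\le kd$. Put
$$\widehat Y=Q\cap[\min Y-d,\ \max Y+d].$$
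This interval has at most $(k+2)d$ edges. By (W2), **the edges of $\widehat Y$ have pairwise different labels**.

**Step 2: tests.** Call a map $\psi\colon X\to B$ *admissible* if it sends at most one letter to $e_{01}$, at most one letter to $e_{10}$, and all other letters to $1$. Extend $\psi$ to words over $X\cup X^{-1}$.

A *$\psi$-colouring* of $\widehat Y$ is a map $c_Y\colon\widehat Y\to\{0,1\}$ such that
$$c_Y(j-1)\,\psi(w_j)=c_Y(j)\qquad\text{whenever }j-1,\,j\in\widehat Y.$$
Such a colouring always exists. Indeed, by Step 1 at most one edge of $\widehat Y$ is sent to $e_{01}$ and at most one to $e_{10}$. If there are no such edges, either constant colouring works. Otherwise, start with the colour required by the first such edge, and switch colour at each such edge.

If a walk labelled $\sigma$ leads from $p$ to $q$ inside $\widehat Y$, then
$$c_Y(p)\,\psi(\sigma)=c_Y(q).\tag{2}$$

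A *test* consists of an admissible $\psi$ and a $\psi$-colouring $c_Y$ of $\widehat Y$ for each component $Y$. These colourings need not agree where the intervals overlap. Given a test, define $c\colon Q\to\{0,1\}$ by $c(p)=c_Y(p)$, where $Y$ is the component containing $p$. Define $b_1,\dots,b_k\in B$ by
$$b_i=\begin{cases}\psi(\tau_i)&\text{if $i$ is large},\\ e_{c(p)c(q)}&\text{if }t_i=\{(p,q)\},\\ 0&\text{if }t_i=\varnothing.\end{cases}$$

Then $pt_i=q$ implies $c(p)b_i=c(q)$. This is immediate if $i$ is not large. If $i$ is large, then $p$ and $q$ lie in the same component $Y$, and the walk labelled $\tau_i$ stays in $\widehat Y$ by Lemma 6(a), so (2) applies.

The implication passes to inverses and products. Write $\mathbf t=(t_1,\dots,t_k)$ and $\mathbf b=(b_1,\dots,b_k)$. For every word $u$ in $x_1^{\pm1},\dots,x_k^{\pm1}$ and every test, we obtain
$$p\,u(\mathbf t)=q\quad\Longrightarrow\quad c(p)\,u(\mathbf b)=c(q).\tag{3}$$

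**Step 3: if $p\ne q$, then some test has $c(p)\ne c(q)$.** If $p$ and $q$ lie in different components, send every letter to $1$ and choose different constant colourings for these two components.

If $p<q$ lie in the same component $Y$, send $w_{p+1}$ to $e_{01}$ and all other letters to $1$. This letter labels only one edge of $\widehat Y$, so $c(p)=0$ and $c(q)=1$.

**Step 4: if $\varepsilon=\pm1$ and $p\notin\operatorname{dom}t_i^{\varepsilon}$, then some test has $c(p)\notin\operatorname{dom}b_i^{\varepsilon}$.** If $t_i$ is empty, any test works. If $t_i$ has rank one, apply Step 3 to $p$ and the unique point of $\operatorname{dom}t_i^\varepsilon$.

Let $i$ be large, and let $Y$ be the component of $p$. Write $\tau_i^\varepsilon=\sigma y\sigma'$, where $\sigma$ is the longest prefix that can be read from $p$, and $y\in X\cup X^{-1}$. Let $q$ be the end of the walk labelled $\sigma$ from $p$.

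The displacement after each step of a walk depends only on its label, and $[\tau_i^\varepsilon]$ has rank at least two. By Lemma 6(a), our walk therefore stays at distance less than $d$ from $p$. So $\widehat Y$ contains the walk and all edges of the path $Q$ incident with $q$.

Write $y=x$ or $y=x^{-1}$, with $x\in X$. Define $\psi$ by the following table, sending every unlisted letter to $1$.

| Case | Values of $\psi$ | $c_Y(q)$ | $\operatorname{dom}\psi(y)$ |
|---|---|---|---|
| $y=x,\ q<\ell$ | $w_{q+1}\mapsto e_{01},\ x\mapsto e_{10}$ | $0$ | $\{1\}$ |
| $y=x^{-1},\ q>0$ | $w_q\mapsto e_{01},\ x\mapsto e_{10}$ | $1$ | $\{0\}$ |
| $y=x,\ q=\ell$ | $x\mapsto e_{01}$ | $1$ | $\{0\}$ |
| $y=x^{-1},\ q=0$ | $x\mapsto e_{01}$ | $0$ | $\{1\}$ |

In the first two rows, the two listed letters differ because $y$ cannot be read from $q$, and the stated colour of $q$ is forced. In the last two rows, the stated colour is forced if $x$ labels an edge of $\widehat Y$. If it does not, we take the constant colouring with that value. Choose arbitrary $\psi$-colourings for the other components.

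In every case, (2) gives $c(p)\psi(\sigma)=c_Y(q)\notin\operatorname{dom}\psi(y)$. Hence $b_i^\varepsilon=\psi(\sigma y\sigma')$ is undefined at $c(p)$.

**Step 5: conclusion.** Let $u\approx v$ be an identity of $B$ in $x_1,\dots,x_k$. Since $B$ and $T_w$ are inverse semigroups, we may take $u$ and $v$ to be words in the $x_i^{\pm1}$. Suppose that $p\,u(\mathbf t)=q$. By (3),
$$c(p)\,v(\mathbf b)=c(p)\,u(\mathbf b)=c(q)\qquad\text{for every test}.\tag{4}$$

Suppose that $p\,v(\mathbf t)$ is undefined. Then $v=v'x_i^\varepsilon v''$, where $v'$ and $v''$ may be empty, and $p'=p\,v'(\mathbf t)$ is defined but lies outside $\operatorname{dom}t_i^\varepsilon$. Take the test that Step 4 provides for $p'$. By (3), $c(p)v'(\mathbf b)=c(p')$, so $c(p)v(\mathbf b)$ is undefined. This contradicts (4).

Thus $p\,v(\mathbf t)=q'$ for some $q'$. By (3) and (4), $c(q')=c(q)$ for every test, and Step 3 gives $q'=q$.

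We have shown that $u(\mathbf t)\subseteq v(\mathbf t)$. The reverse inclusion follows by symmetry. ∎

**Proof of Theorem 2(a).** Let $w,w'\in W_{k,s}$ be distinct. By (1), the identity $w\approx w'$ fails in $T_w$. By Proposition 7, it therefore fails in $B^{(k)}$. Apply Lemma 5. ∎

**Remark.** The semigroups $T_w$ are finite, so the proof also gives infinite rank in the sense used in [1]. Let $C$ be finite with $B\in\operatorname{var}C$. For every $k\ge3$, the count in Lemma 5 yields some $T_w\notin\operatorname{var}C$. By Proposition 7, all its $k$-generated subalgebras lie in $\operatorname{var}B$.

## 4. Sparse words

**Proof of Theorem 2(b).** Let $A$ be a finite semigroup for which all sparse words are isoterms. Since $k\ge3$, the variety $A^{(k)}$ consists of semigroups. By Lemma 5, it suffices to show that each $w\in W_{k,s}$ is an isoterm for $A^{(k)}$.

Suppose not, and consider the first step that changes $w$ in an equational deduction. It replaces a factor $\theta(u)$ of $w$ by $\theta(v)$. Here $u\approx v$ is an identity of $A$ in at most $k$ variables, $u\ne v$, and $\theta$ substitutes nonempty words for variables. We show that $u$ is sparse, which is a contradiction.

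If $u$ is not sparse, it has a factor $xu'x$ all of whose variables occur more than once in $u$. Choose a shortest such factor. Then the variables of $xu'$ are pairwise different, so $|xu'|\le k$.

For each variable $y$ of this factor, $\theta(y)$ occurs at least twice in $w$. Hence $|\theta(y)|<d$ by (W1). The first letter of $\theta(x)$ therefore recurs in $w$ at distance $|\theta(xu')|<kd$. This contradicts (W2). ∎

## 5. Inverse semigroups and other examples

We use standard facts about Green's relations in finite semigroups [4]. In particular, if $x$ and $y$ lie in a $\mathcal J$-class $J$, then $xy\in J$ if and only if $L_x\cap R_y$ contains an idempotent. In that case $xy\in R_x\cap L_y$.

An involution interchanges $\mathcal R$ and $\mathcal L$ and preserves the $\mathcal J$-order. A *projection* is an element $p$ with $p=p^2=p^*$.

**Lemma 8.** Let $M$ be a finite involution monoid in which every idempotent is $\mathcal R$-related to a projection. If some regular element of $M$ lies in no subgroup, then $B\in\operatorname{var}M$.

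*Proof.* Let $a$ be such an element, and let $J$ be its $\mathcal J$-class. Both $a$ and $a^*$ are $\mathcal R$-related to idempotents. Hence there are projections $p_0,p_1$ with $p_0\mathrel{\mathcal R}a\mathrel{\mathcal L}p_1$.

Put $H_{ij}=R_{p_i}\cap L_{p_j}$. These sets are nonempty, and $H_{ij}^*=H_{ji}$. The class $H_{01}$ contains $a$, so it has no idempotent. The same is then true of $H_{10}$. It follows that $p_0$ and $p_1$ are neither $\mathcal R$- nor $\mathcal L$-related, so the four sets $H_{ij}$ are disjoint.

Let $I$ be the ideal of elements strictly $\mathcal J$-below $J$. Since $J$ contains a projection, $I^*=I$. The fact recalled above gives
$$H_{ij}H_{jl}\subseteq H_{il},\qquad H_{ij}H_{j'l}\subseteq I\quad(j\ne j').$$
Also $1\notin J\cup I$, because the $\mathcal J$-class of $1$ is a group.

Hence $\{1\}\cup I\cup\bigcup H_{ij}$ is a subalgebra of $M$. It maps homomorphically onto $B$ by $1\mapsto1$, $I\to\{0\}$ and $H_{ij}\to\{e_{ij}\}$. ∎

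**Proof of Theorem 1.** Theorem 2(a) gives (1)⇒(2), and (K) gives (2)⇒(1).

Condition (3) is an identity, obtained by writing $a=yy^{-1}xyy^{-1}$. It fails in $B$ at $y=1$, $x=e_{01}$. So (3)⇒(2).

If (3) fails for $e$ and $a$, then $a$ lies in no subgroup of the inverse monoid $eSe$. All idempotents of $eSe$ are projections, so Lemma 8 gives $B\in\operatorname{var}S$. So (2)⇒(3). ∎

**Corollary 9.** The following involution semigroups are strongly nonfinitely based:

- (a) every finite involution monoid that satisfies $xx^*x\approx x$ and is not a union of groups, in particular the symmetric inverse monoid of every finite degree $n\ge2$;
- (b) the semigroup of all subsets of a finite group $G$, with elementwise multiplication and inversion, whenever $G$ has a non-normal subgroup.

*Proof.* By Theorem 2(a), it suffices to check the hypotheses of Lemma 8.

(a) Every element is regular, and each idempotent $e$ is $\mathcal R$-related to the projection $ee^*$.

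(b) The idempotents are the empty set and the subgroups of $G$, and all are projections. Choose a subgroup $H$ and $g\in G$ with $g^{-1}Hg\ne H$, and put $a=Hg$. Then $aa^{-1}a=a$. For $n\ge2$ we have $|a^n|\ge|HgH|>|a|$. So $a$ is regular and lies in no subgroup. ∎

Part (b) removes the solvability hypothesis from [7, Theorem 1.3].

## 6. Proof of Theorem 3

The *Zimin words* are $Z_1=x_1$ and $Z_{n+1}=Z_nx_{n+1}Z_n$. The *twisted semilattice* $\mathrm{TSL}$ is the three-element semilattice $\{e,e^*,0\}$, in which $ee^*=0$ and the involution swaps $e$ and $e^*$. The *hypercentre* of a finite group is the last term of its upper central series. The quotient by the hypercentre has trivial centre.

For involution semigroups, the word $v$ in the definition of an isoterm may contain starred variables. We use three published results.

**(S)** (M. Sapir [15].) If a finite semigroup $S$ is INFB, then so is $fSf$ for some idempotent $f$. If a finite monoid $M$ is INFB, then there are $a\in M$, an idempotent $e\in MaM$, and $h\ge1$ such that:

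- $M$ satisfies $x^n\approx x^{n+h}$ for some $n\ge1$;
- $eae$ and $ea^{h+1}e$ do not lie in a common coset of the hypercentre of the maximal subgroup $H_e$.

**(T)** (Auinger, Dolinka, Pervukhina and Volkov [2].) If $S$ is a finite involution semigroup with INFB reduct and $\mathrm{TSL}\in\operatorname{var}S$, then $S$ is INFB.

**(Z)** (Auinger, Dolinka and Volkov [3].) A finite involution semigroup for which all Zimin words are isoterms is INFB.

Let $S$ be a finite involution semigroup with INFB reduct, and assume $B\notin\operatorname{var}S$. We prove that $S$ is INFB. By (T), we may also assume $\mathrm{TSL}\notin\operatorname{var}S$.

**Step 1: projections.** We claim that for each idempotent $e\in S$ there is a projection $p\in\langle e,e^*\rangle$ with $ep=p$ and $pe=e$. (Compare [2].)

Let $I$ be the set of values of products of $e$ and $e^*$ in which both symbols occur. It is an ideal of $\langle e,e^*\rangle$ and is closed under the involution. If $e\notin I$, then $e^*\notin I$ and $e\ne e^*$, so the Rees quotient is $\mathrm{TSL}$. Hence $e\in I$.

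Multiplying such an expression for $e$ by $e$ on both sides gives $e=(ee^*)^je$ for some $j\ge1$. Then $p=(ee^*)^j$ has the required properties.

For such $e$ and $p$, the map $x\mapsto xp$ is a monoid isomorphism $eSe\to pSp$, with inverse $y\mapsto ye$. By (S), there is therefore a projection $q$ such that the involution monoid $M=qSq$ has INFB reduct.

Every idempotent of $M$ is $\mathcal R$-related in $M$ to a projection. By Lemma 8, every regular element of $M$ lies in a subgroup. Thus every regular $\mathcal J$-class of $M$ is a union of groups, and so is a subsemigroup.

**Step 2: a quotient $K$.** Take $a,e,h$ for $M$ from (S). Let $p\in M$ be a projection with $ep=p$ and $pe=e$. Let $J$ be the $\mathcal J$-class of $e$ in $M$, and put
$$N=\{x\in M:e\in MxM\}.$$
The set $N$ contains $1,a,e,p$. It is closed under the involution because $p\in J$.

It is also closed under multiplication. Indeed, if $e=uxv=u'yv'$, then $eux$ and $yv'e$ lie in $J$. So does their product, and hence $xy\in N$.

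Consequently, for $x\in N$ we have $exe\in J\cap eMe=H_e$. Likewise $pxp$ lies in the group $G=H_p$. Let $\overline G$ be the quotient of $G$ by its hypercentre, and define
$$\varphi\colon N\to\overline G,\qquad \varphi(x)=\overline{pxp}.$$
Since $g=pgp$ for $g\in G$,
$$\varphi(xgy)=\varphi(x)\,\overline g\,\varphi(y)\qquad(x,y\in N,\ g\in G).\tag{5}$$
The isomorphism $H_e\to G$ given by right multiplication by $p$ sends $exe$ to $p(ex)p$. Therefore (S) gives
$$\varphi(ea)\ne\varphi(ea^{h+1}).\tag{6}$$
In particular, $\overline G$ is nontrivial. It has trivial centre, so it is nonabelian.

Define a congruence on the monoid $N$ by
$$x\sim x'\iff\varphi(yxz)=\varphi(yx'z)\ \text{ for all }y,z\in N.$$
The involution restricts to an anti-automorphism of $G$, so it preserves the hypercentre. Thus $\varphi(x)$ determines $\varphi(x^*)$, and $\sim$ respects the involution. Hence $K=N/{\sim}$ is a finite involution monoid in $\operatorname{var}S$. It has the following properties.

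- **(i)** $K$ is not commutative, because $\overline G$ is not.
- **(ii)** The class $b$ of $a$ lies in no subgroup of $K$. Otherwise the identity $x^n\approx x^{n+h}$ would give $b=b^{h+1}$, contrary to (6).
- **(iii)** Every regular element of $K$ lies in a subgroup. Indeed, since $N$ is finite, such an element has a regular preimage $x\in N$. By Step 1, $x=x^{j+1}$ for some $j\ge1$.

In the remaining steps words may be empty, and the empty word has value $1$.

**Step 3: if $K$ satisfies $x\approx v$, where $v$ is a word in $x$ and $x^*$, then $v$ is the word $x$.** If $v$ is empty, then $K$ is trivial. If $v=x^*$, then $K$ is commutative. Both contradict (i).

Suppose $|v|\ge2$. Iterating the identity expresses $b$ as a product of more than $|K|$ factors from $\{b,b^*\}$. Two prefixes of this product have the same value. Hence $b=yz$ and $y=yt$ for some $y,z\in K$ and some nonempty product $t$ of $b$ and $b^*$. Let $f$ be the idempotent power of $t$. Then $b=yfz$, so $b\le_{\mathcal J}f$.

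Also $f\le_{\mathcal J}b$ or $f\le_{\mathcal J}b^*$. In the second case $b\le_{\mathcal J}b^*$, and applying the involution gives $b^*\le_{\mathcal J}b$. In both cases $b\mathrel{\mathcal J}f$, so $b$ is regular. This contradicts (ii) and (iii).

**Step 4: splitting an identity.** Suppose that $K$ satisfies $u_0xu_1\approx v_0xv_1$, where neither $x$ nor $x^*$ occurs in $u_0,u_1,v_0,v_1$. We claim that $K$ satisfies $u_0\approx v_0$ and $u_1\approx v_1$.

Evaluate the variables other than $x$ in $N$, and let $\alpha_i$ and $\gamma_i$ be the values of $u_i$ and $v_i$. Take $y_0,z_0,y_1,z_1\in N$ and $g\in G$. Substitute $z_0gy_1$ for $x$, and multiply both sides by $y_0$ on the left and $z_1$ on the right. By (5),
$$\varphi(y_0\alpha_0z_0)\,\overline g\,\varphi(y_1\alpha_1z_1)=\varphi(y_0\gamma_0z_0)\,\overline g\,\varphi(y_1\gamma_1z_1).$$
Put
$$\lambda=\varphi(y_0\gamma_0z_0)^{-1}\varphi(y_0\alpha_0z_0),\qquad \mu=\varphi(y_1\gamma_1z_1)\,\varphi(y_1\alpha_1z_1)^{-1}.$$
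Then $\lambda\overline g=\overline g\mu$ for all $\overline g\in\overline G$. Thus $\lambda=\mu$ is central, and hence trivial. Since the $y_i$ and $z_i$ were arbitrary, $\alpha_0\sim\gamma_0$ and $\alpha_1\sim\gamma_1$. This proves the claim.

**Step 5: Zimin words are isoterms for $K$.** Let $u$ be a factor of a Zimin word, and suppose that $K$ satisfies $u\approx v$. We prove $u=v$ by induction on $|u|$.

If $u$ is empty, identify all variables of $v$ with $x$ and multiply both sides by $x$. Step 3 shows that $v$ is empty.

If $u$ is nonempty, its variable $x$ of largest index occurs exactly once in it. Write $u=u_0xu_1$. Substituting $1$ for all other variables and applying Step 3 shows that $v=v_0xv_1$, with no further occurrence of $x$ or $x^*$. Step 4 and the induction hypothesis give $u_0=v_0$ and $u_1=v_1$.

By (Z), $K$ is INFB. Since $K\in\operatorname{var}S$, so is $S$. This proves the first assertion of Theorem 3. The second follows from Theorem 2(a). ∎

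## References

1. J. Almeida, M. Kufleitner, M. H. Shahzamanian, *Nilpotency and strong nilpotency for finite semigroups*, arXiv preprint, July 2017.
2. K. Auinger, I. Dolinka, T. V. Pervukhina, M. V. Volkov, *Unary enhancements of inherently nonfinitely based semigroups*, Semigroup Forum 89 (2014); arXiv:1301.3275.
3. K. Auinger, I. Dolinka, M. V. Volkov, *Matrix identities involving multiplication and transposition*, J. Eur. Math. Soc. 14 (2012); arXiv:0902.1155.
4. A. H. Clifford, G. B. Preston, *The Algebraic Theory of Semigroups*, Vol. I, Amer. Math. Soc., 1961.
5. A. Ehrenfeucht, G. Rozenberg, *Partial (set) 2-structures*, Parts I and II, Acta Informatica 27 (1990).
6. S. V. Gusev, O. B. Sapir, M. V. Volkov, *Strongly nonfinitely based monoids*, J. Comb. Algebra 9 (2025), 129–144; arXiv:2301.12426.
7. S. V. Gusev, M. V. Volkov, *Semiring and involution identities of power groups*, arXiv:2206.08761.
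8. J. Kad'ourek, *On varieties of combinatorial inverse semigroups I*, Semigroup Forum 43 (1991).
9. J. Kad'ourek, *On bases of identities of finite inverse semigroups with solvable subgroups*, Semigroup Forum 67 (2003).
10. E. I. Kleiman, *On basis of identities of Brandt semigroups*, Semigroup Forum 13 (1977).
11. E. I. Kleiman, *Bases of identities of varieties of inverse semigroups*, Siberian Math. J. 20 (1979).
12. S. Oates, M. B. Powell, *Identical relations in finite groups*, J. Algebra 1 (1964).
13. M. M. Ren, M. Y. Yue, Y. L. Zhou, *The six-element additively idempotent semiring $B_2^1$ is inherently nonfinitely based*, arXiv:2610.12491; see also arXiv:2609.27641.
14. M. V. Sapir, *Problems of Burnside type and the finite basis property in varieties of semigroups*, Math. USSR-Izv. 30 (1988).
15. M. V. Sapir, *Inherently nonfinitely based finite semigroups*, Math. USSR-Sb. 61 (1988), 155–166.
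16. M. V. Sapir, *Identities of finite inverse semigroups*, Internat. J. Algebra Comput. 3 (1993).
17. X. Shao, M. Yue, *Finite bases for Brandt semirings and naturally semilattice-ordered inverse semigroups*, arXiv:2610.12014.
18. M. V. Volkov, *The finite basis problem for finite semigroups*, Sci. Math. Jpn. 53 (2001).
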